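\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Standing Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Span}{\operatorname{Span}}

\begin{document}

\title{Badly approximable points on manifolds and averaged quadratic forms}
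\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
L.~Yang proved that the points of a $C^n$ non-degenerate submanifold of $\R^n$ which are badly approximable for each of countably many weights form a set of full Hausdorff dimension. We give a short elementary proof by describing a winning strategy for Schmidt's game. The strategy measures sublattices of $\Z^{n+1}$ with a quadratic form averaged over the current ball of the game. It needs no quantitative non-divergence estimate, and it treats manifolds of all dimensions at once.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Badly approximable vectors}
An $n$-dimensional \emph{weight} is a vector $\br=(r_1,\dots,r_n)$ with non-negative entries whose sum is $1$.

\begin{definition}
The set $\Bad(\br)$ consists of those $\bx\in\R^n$ for which
\[
\inf\Big\{\max_{1\le j\le n}|q|^{r_j}|qx_j+p_j| : (p_1,\dots,p_n,q)\in\Z^{n+1},\ q\neq0\Big\}>0 .
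\]
\end{definition}

These sets are Lebesgue null, so there is no obvious reason why they should meet one another, or meet a given curve. In the plane the first question was raised by Schmidt and answered by Badziahin, Pollington and Velani \cite{BPV}. An \cite{An} then showed that each $\Bad(r_1,r_2)$ is winning. The second question goes back to Davenport, and for planar curves it was answered in \cite{BV} and \cite{ABV}.

For general $n$, Beresnevich \cite{Ber} proved that countable intersections of the sets $\Bad(\br)$ have full dimension on analytic non-degenerate manifolds, provided that the positive entries of the weights stay away from $0$. Yang \cite{Yang} removed this proviso and replaced analyticity by $C^n$ smoothness. Our purpose is to give a simple proof of his theorem.

\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean norm on $\R^k$ and on its exterior powers. Balls are closed and Euclidean, and $\B$ is the unit ball of $\R^m$. For a scalar or vector valued function $f$ on a ball $B$, put
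\[
\|f\|_B:=\Big(\frac1{\operatorname{vol}B}\int_B\|f(s)\|^2\,ds\Big)^{1/2}.
\]
The relation $X\ll Y$ means that $X$ is at most a constant multiple of $Y$. Countable sets may be finite.

\subsection{Main results}
Let $\Omega\subset\R^m$ be open and non-empty, and let $d\ge1$. A map $\bphi=(\varphi_1,\dots,\varphi_n):\Omega\to\R^n$ is \emph{$C^d$ non-degenerate} if it is of class $C^d$ and, at every point, its partial derivatives of orders $1,\dots,d$ span $\R^n$. A submanifold is $C^d$ non-degenerate if it has local parametrizations of this kind. The main theorems of \cite{Yang}, including their versions for manifolds, are contained in the case $d=n$ of the next two statements.

\begin{theorem}\label{thm:main}
Let $\mathcal U\subset\R^n$ be a $C^d$ non-degenerate submanifold of dimension $m$ or, with $m=1$, the image of a $C^d$ non-degenerate curve. For every countable set $W$ of $n$-dimensional weights,
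\[
\dim_H\Big(\bigcap_{\br\in W}\Bad(\br)\cap\mathcal U\Big)=m .
\]
\end{theorem}

\begin{theorem}\label{thm:family}
For every countable set $W$ of $n$-dimensional weights and every countable family $\Phi$ of $C^d$ non-degenerate maps $\Omega\to\R^n$,
\[
\dim_H\Big(\bigcap_{\bphi\in\Phi}\bigcap_{\br\in W}\bphi^{-1}(\Bad(\br))\Big)=m .
\]
\end{theorem}

Both follow from a statement about Schmidt's game, which is recalled in \S\ref{sub:game}.

\begin{theorem}\label{thm:winning}
There is $\alpha\in(0,1)$, depending only on $m$ and $d$, such that for every $C^d$ non-degenerate map $\bphi:\Omega\to\R^n$ and every weight $\br$, the set $\bphi^{-1}(\Bad(\br))\cup(\R^m\setminus\Omega)$ is $\alpha$-winning.
\end{theorem}

The same strategy shows that this set is hyperplane absolute winning; see \S\ref{sub:haw}.

\subsection{Bounded orbits and earlier proofs}
By the correspondence of Dani \cite{Dani} and Kleinbock \cite{Kl}, a vector lies in $\Bad(\br)$ exactly when a certain orbit of a diagonal flow is bounded in the space of lattices. Yang constructs such orbits by means of Cantor rich sets. The intervals that he removes fall into four classes, which are estimated by lattice point counting, quantitative non-divergence \cite{KM} and a theorem of Bernik, Kleinbock and Margulis.

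Beresnevich, Nesharim and Yang later replaced the counting by a second diagonal action, and obtained winning properties on analytic curves \cite{BNY22} and in $\R^n$ \cite{BNY21}. Their method was extended to analytic manifolds and affine subspaces by Datta and Shao \cite{DS}, and to matrices and general homogeneous spaces by Wu \cite{Wu1,Wu2}. These proofs combine quantitative non-divergence for fractal measures with generalized Cantor sets or the Cantor potential game. Where they concern non-degenerate manifolds they assume analyticity.

The proof below uses none of these tools. Beyond calculus and linear algebra, it quotes only Schmidt's theorem on intersections and dimension of winning sets.

\subsection{The averaging technique}
Given a ball $B$ and a time $t$, each point of $B$ determines, through the flow, a quadratic form on $\R^{n+1}$ of determinant $1$. There are then two ways to measure a sublattice of $\Z^{n+1}$. One can average its covolume over $B$, which gives essentially the quantity $M$ defined below. Or one can average the form first and then take the covolume $D$. The first is easy to control in a game, since it depends on a bounded number of linear combinations of $1,\varphi_1,\dots,\varphi_n$. The second is good for counting, since it comes from a single Euclidean structure.

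In general $D$ is much larger than $M$. The main observation is that the two are comparable at the \emph{first} time at which $M$ falls below a slowly growing threshold. It follows that, for given $B$ and $t$, at most one sublattice of each rank becomes dangerous. Moreover, averaging makes the covolume of $\Z^{n+1}$ itself exponentially large when $t$ is far ahead of the scale of $B$. This leaves room for the thresholds to grow, so a danger which lies far ahead is not urgent, and a greedy rule deals with all dangers in time.

Several ingredients have earlier sources. Controlling exterior products during a game goes back to Schmidt \cite{Sch69}. Lemma \ref{lm:cov}, used with exponents that are quadratic in the rank, is a device of Eskin, Margulis and Mozes \cite[\S5]{EMM}. Dangers are classified by the gap between time and scale in \cite{BPV,Ber,Yang}. Thresholds depending exponentially on this gap, with obstructions excluded by earlier stages of the construction, appear in \cite{BNY21,BNY22}. A relative of Lemma \ref{lm:estimates}(2) is used in \cite[\S3]{DS}, where a multivector is bounded by its contracting part at a time when two of its components are balanced. Lemma \ref{lm:functions} is a one-scale substitute for the $(C,\alpha)$-good property of \cite{KM}. The greedy rule is a potential argument in the manner of Erd\H os and Selfridge \cite{ES}; compare the percentage game of \cite{BFS} and the potential game of \cite{FSU}.

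\subsection{Organization of the paper}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:strategy} compares $M$ with $D$ and describes the strategy. Section \ref{sec:count} counts dangerous sublattices, and \S\ref{sec:proof} shows that the strategy wins.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schmidt's game}\label{sub:game}
Let $\alpha,\beta\in(0,1)$. Bob and Alice take turns to choose balls $B_0\supset A_0\supset B_1\supset A_1\supset\cdots$ in $\R^m$. The radius of Alice's ball $A_q$ is $\alpha$ times that of $B_q$, and the radius of Bob's ball $B_{q+1}$ is $\beta$ times that of $A_q$. The common point of the balls is the \emph{outcome}. A set $S$ is \emph{$\alpha$-winning} if, for every $\beta$, Alice can force the outcome to lie in $S$.

\begin{theorem}[Schmidt \cite{Sch66}]\label{thm:schmidt}
A countable intersection of $\alpha$-winning subsets of $\R^m$ is $\alpha$-winning, and every $\alpha$-winning set has Hausdorff dimension $m$.
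\end{theorem}

Consequently $\dim_H(S\cap\Omega)=m$ for every $\alpha$-winning set $S$. Indeed, the $\alpha$-winning set $\bigcap_{z\in\mathbb Q^m}(S+z)$ is covered by the rational translates of $S\cap\Omega$.

\subsection{Sublattices of $\Z^{n+1}$}
By a \emph{sublattice} we always mean a primitive one, that is, the intersection of $\Z^{n+1}$ with a linear subspace. It is \emph{proper} if its rank $i$ satisfies $1\le i\le n$. The exterior product of a basis of $\Delta$ is denoted by $\bv_\Delta$; it is defined up to sign. For a positive definite quadratic form $Q$ on $\R^{n+1}$, let $\cov_Q(\Delta)$ be the square root of the Gram determinant of a basis of $\Delta$, with $\cov_Q(\{0\})=1$. This is monotone in $Q$.

\begin{lemma}\label{lm:cov}
Let $\Delta,\Delta'$ be sublattices and $\Delta\vee\Delta':=\Z^{n+1}\cap\Span(\Delta\cup\Delta')$. Then
\[
\cov_Q(\Delta\cap\Delta')\cov_Q(\Delta\vee\Delta')\le\cov_Q(\Delta)\cov_Q(\Delta').
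\]
\end{lemma}

\begin{proof}
Projection to the $Q$-orthogonal complement of $\Delta\cap\Delta'$ divides all four covolumes by $\cov_Q(\Delta\cap\Delta')$, so we may assume that $\Delta\cap\Delta'=\{0\}$. Then $\Delta+\Delta'$ has finite index in $\Delta\vee\Delta'$, and its covolume is at most $\cov_Q(\Delta)\cov_Q(\Delta')$ by Hadamard's inequality.
\end{proof}

\subsection{The action on exterior powers}
Fix a weight $\br$ and a number $b>1$, and put
\[
g(t):=\operatorname{diag}(b^t,b^{-r_1t},\dots,b^{-r_nt}),\qquad
U(\bx):=\begin{bmatrix}1&\bx^{\mathrm T}\\0&\mathrm I_n\end{bmatrix}.
\]
Let $\bw_+,\bw_1,\dots,\bw_n$ be the standard basis of $\R^{n+1}$. For $J\subset\{1,\dots,n\}$ write $\bw_J=\bigwedge_{j\in J}\bw_j$ and $r_J=\sum_{j\in J}r_j$. An element of $\bigwedge^i\R^{n+1}$ has the form $\bv=\sum_Jv_J\bw_J+\sum_Iv_{+I}\,\bw_+\wedge\bw_I$, where $\sharp J=i$ and $\sharp I=i-1$. Since $U(\bx)$ fixes $\bw_+$ and sends $\bw_j$ to $\bw_j+x_j\bw_+$,
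\begin{equation}\label{eq:action}
g(t)U(\bx)\bv=\sum_Jb^{-r_Jt}v_J\bw_J+\sum_Ib^{(1-r_I)t}\Big(v_{+I}+\sum_{j\notin I}\pm v_{I\cup\{j\}}x_j\Big)\bw_+\wedge\bw_I .
\end{equation}
We need only the easy half of the Dani--Kleinbock correspondence.

\begin{lemma}\label{lm:dani}
Let $0<\delta\le1$. If $\|g(t)U(\bx)\bv_\Delta\|\ge\delta$ for all integers $t\ge0$ and all sublattices $\Delta$ of rank $n$, then $\bx\in\Bad(\br)$.
\end{lemma}

\begin{proof}
Every non-zero element of $\bigwedge^n\Z^{n+1}$ is an integer multiple of some $\bv_\Delta$. So by \eqref{eq:action}, for every $(p_1,\dots,p_n,q)\in\Z^{n+1}$ with $q\ne0$,
\[
b^{-t}|q|+\sum_{j=1}^nb^{r_jt}|qx_j+p_j|\ge\delta .
\]
Choose $t$ with $2|q|/\delta\le b^t<2b|q|/\delta$. Then $b^{r_jt}|qx_j+p_j|\ge\delta/(2n)$ for some $j$, and hence $|q|^{r_j}|qx_j+p_j|\ge\delta^2/(4nb)$.
\end{proof}

\subsection{Non-degenerate functions on small balls}
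Call a finite dimensional space $\cF$ of real functions on $\Omega$ \emph{regular} if, for some $0\le e\le d$, its elements are of class $C^e$, and no non-zero element has all its derivatives of orders $0,\dots,e$ vanishing at one point. If $\bphi$ is $C^d$ non-degenerate, then the functions
\begin{equation}\label{eq:fa}
f_{\ba}:=a_0+a_1\varphi_1+\dots+a_n\varphi_n,\qquad\ba\in\R^{n+1},
\end{equation}
form a regular space, and $\ba\mapsto\|f_{\ba}\|_B$ is a norm for every ball $B\subset\Omega$.

\begin{lemma}\label{lm:functions}
There is $\alpha=\alpha(m,d)\in(0,1)$ with the following property. Given a regular space $\cF$, a ball $B_*\subset\Omega$ and $R>1$, there is $c>0$ such that every ball $B\subset B_*$ of sufficiently small radius $\rho$ satisfies the following.
\begin{enumerate}
\item $\|f\|_{B'}\ge c\|f\|_B$ for all $f\in\cF$ and all balls $B'\subset B$ of radius $\rho/R$.
\item For any countable family of functions $f_k\in\cF$ with assigned non-negative masses, there is a ball $A\subset B$ of radius $\alpha\rho$ such that the indices $k$ with $\min_A|f_k|<\alpha\|f_k\|_B$ carry at most a quarter of the total mass.
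\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cP$ be the compact set of polynomials $P$ on $\R^m$ of degree at most $d$ with $\|P\|_{\B}=1$. For $B=z+\rho\B$ and $f\in\cF\setminus\{0\}$, define $f^B(y):=f(z+\rho y)/\|f\|_B$ on $\B$. We claim that
\begin{equation}\label{eq:taylor}
\min_{P\in\cP}\max_{\B}|f^B-P|\to0\quad\text{as }\rho\to0,\quad\text{uniformly in $f$ and $B\subset B_*$.}
\end{equation}
We may take $f$ in the unit sphere of $\cF$ for some fixed norm. Taylor's formula gives $f(z+\rho y)=T(y)+o(\rho^e)$ uniformly, with $\deg T\le e$. By regularity and compactness, some coefficient of $T$ has absolute value $\gg\rho^e$. So $\|T\|_{\B}\gg\rho^e$, and $P=T/\|T\|_{\B}$ proves \eqref{eq:taylor}.

By compactness, $\|P\|_{B'}$ has a positive minimum $2c$ over all $P\in\cP$ and all balls $B'\subset\B$ of radius $1/R$. Together with \eqref{eq:taylor} this gives (1).

There is $\eta>0$ such that, for each $P\in\cP$, the set $\{|P|\le\eta\}$ fills at most $1/8$ of the volume of $\B$. Otherwise a limit polynomial in $\cP$ would vanish on a set of positive measure. Let $\Lambda$ be a common Lipschitz constant for $\cP$ on $\B$, and choose $\alpha\in(0,1)$ with $(\Lambda+2)\alpha\le\eta$ and $(1-\alpha)^m\ge1/2$. Take $\rho$ so small that the left side of \eqref{eq:taylor} is at most $\alpha$, and pick $y$ uniformly at random in $(1-\alpha)\B$. For each $P\in\cP$, with probability at least $3/4$ we have $|P(y)|>\eta$, and then $|P|\ge2\alpha$ on $y+\alpha\B$. So for each $f\ne0$, with probability at least $3/4$ we have $|f^B|\ge\alpha$ on $y+\alpha\B$. For the ball $A=z+\rho(y+\alpha\B)$, the expected mass of the exceptional indices is therefore at most a quarter of the total. This gives (2).
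\end{proof}

\section{Construction of the strategy}\label{sec:strategy}

We begin the proof of Theorem \ref{thm:winning}. Take $\alpha$ from Lemma \ref{lm:functions}, fix $\beta\in(0,1)$, and put $R:=(\alpha\beta)^{-1}$. The radius of $B_q$ is then $R^{-q}$ times that of $B_0$. Let $\cF$ be the space \eqref{eq:fa}.

\begin{assumption}
We may suppose the following.
\begin{enumerate}[label=\textbf{A.\arabic*}]
\item\label{A1} $r_1\ge\dots\ge r_n>0$.
\item\label{A2} $B_0\subset\Omega$, some partial derivative $\partial_k\varphi_1$ has no zero in $B_0$, and the conclusions of Lemma \ref{lm:functions} hold for $\cF$ and all balls $B\subset B_0$.
\end{enumerate}
\end{assumption}

For \ref{A1}, reorder the coordinates and omit those of weight zero. The shortened map is still $C^d$ non-degenerate, and a vector is badly approximable whenever its shortening is.

For \ref{A2}, cover $\Omega$ by open subsets on each of which some derivative of $\varphi_1$ of order between $1$ and $d$ has no zero. Alice plays arbitrarily until Bob's ball lies in one of these subsets. If this never happens, the outcome is outside $\Omega$ and she wins. On that subset some $\partial_k\varphi_1$ spans a one-dimensional regular space, with $e=d-1$. So once the balls are small, one move given by Lemma \ref{lm:functions}(2) avoids its zeros. Alice then waits until the balls are small enough for $\cF$, and we renumber the moves.

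From now on $b$ is defined by $b^{1+r_1}=R$, and $t,p,q,l$ denote non-negative integers. Constants may depend on $\bphi$, $\br$, $\alpha$, $R$ and $B_0$, but not on later moves.

\subsection{Two ways to measure a sublattice}
For a proper sublattice $\Delta$ write
\[
g(t)U(\bphi(s))\bv_\Delta=\bv^-_\Delta(t)+\bv^+_\Delta(t,s),
\]
where the two terms are the two sums in \eqref{eq:action}. They are orthogonal, the first does not depend on $s$, and the coordinates of $\bv_\Delta^+(t,\cdot)$ belong to $\cF$. Put
\[
M^-_\Delta(t):=\|\bv^-_\Delta(t)\|,\qquad M^+_\Delta(t,q):=\|\bv^+_\Delta(t,\cdot)\|_{B_q},\qquad M_\Delta:=\max\{M^-_\Delta,M^+_\Delta\}.
\]
In \eqref{eq:action} we have $r_J\le1$, and $1-r_I\ge r_n$ because $\sharp I<n$. Hence
\begin{equation}\label{eq:growth}
M^-_\Delta(t+1)\ge b^{-1}M^-_\Delta(t),\qquad M^+_\Delta(t+1,q)\ge b^{r_n}M^+_\Delta(t,q).
\end{equation}

Next consider the positive definite forms
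\[
Q_{t,s}(\ba):=\|g(t)U(\bphi(s))\ba\|^2=b^{2t}f_{\ba}(s)^2+\sum_{j=1}^nb^{-2r_jt}a_j^2 .
\]
Let $\overline Q_{t,q}$ be the mean of $Q_{t,s}$ over $s\in B_q$. For a sublattice $\Delta$ of any rank, put
\[
D_\Delta(t,q):=\cov_{\overline Q_{t,q}}(\Delta).
\]

\begin{lemma}\label{lm:estimates}
There is a constant $C$ such that for all $t$, $q$ and all proper $\Delta$:
\begin{enumerate}
\item $M^+_\Delta(t,0)\ge C^{-1}b^{r_nt}$;
\item $M_\Delta(t,q)\le D_\Delta(t,q)$, and if $M^+_\Delta(t,q)\le b^2M^-_\Delta(t)$ then $D_\Delta(t,q)\le CM_\Delta(t,q)$;
\item $D_\Delta(q,q)\le C\|g(q)U(\bphi(s))\bv_\Delta\|$ for all $s\in B_q$, and $D_\Delta(q,q)\le CM_\Delta(q,q)$;
\item $D_{\Z^{n+1}}(t,q)\ge C^{-1}R^{t-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every coordinate of $\bv_\Delta$ occurs as a coefficient in the second sum of \eqref{eq:action}. So some coordinate of $\bv^+_\Delta(t,\cdot)$ equals $b^{(1-r_I)t}f_{\ba}$ with $\ba\in\Z^{n+1}\setminus\{0\}$, and $\|f_{\ba}\|_{B_0}\gg\|\ba\|\ge1$.

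(2) We omit $\Delta$, $t$ and $q$ from the notation, and first suppose that $M^->0$. The form $\sum_{j\ge1}b^{-2r_jt}a_j^2$ has Gram determinant $(M^-)^2$ on $\Delta$, so $\Span\Delta$ has a basis $\ba_1,\dots,\ba_i$ which is orthonormal for this form. In that basis $Q_{t,s}$ has the matrix $\mathrm I_i+\bh(s)\bh(s)^{\mathrm T}$, where $\bh=b^t(f_{\ba_1},\dots,f_{\ba_i})^{\mathrm T}$. Let $H$ be the mean of $\bh\bh^{\mathrm T}$ over $B_q$. Taking determinants before and after averaging gives
\[
(M^-)^2+\|\bv^+(s)\|^2=(M^-)^2\big(1+\|\bh(s)\|^2\big),\qquad D^2=(M^-)^2\det(\mathrm I_i+H).
\]
By the first identity, the positive semidefinite matrix $H$ has trace $\sigma=(M^+/M^-)^2$. By the second,
\[
(M^-)^2(1+\sigma)\le D^2\le(M^-)^2(1+\sigma)^n,
\]
which proves both claims. If $M^-=0$, then $M^+>0$ and only $M\le D$ is asserted. It follows by continuity: the argument applies to any $i$ independent real vectors in place of a basis of $\Delta$, and the tuples with $M^->0$ are dense because $i\le n$.

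(3) For $s,s'\in B_q$ we have $g(q)U(\bphi(s'))=U(\bx)g(q)U(\bphi(s))$, where
\[
|x_j|=b^{(1+r_j)q}|\varphi_j(s')-\varphi_j(s)|\ll R^qR^{-q}=1
\]
by \ref{A1}. Thus $Q_{q,s'}\ll Q_{q,s}$, and so $\overline Q_{q,q}\ll Q_{q,s}$. This gives the first bound. Squaring it and averaging over $s$ gives the second.

(4) Let $\overline{\bphi}$ be the mean of $\bphi$ over $B_q$, and put $h_j:=b^{(1+r_j)t}(\varphi_j-\overline\varphi_j)$. These functions have mean zero, so the unimodular substitution $(y_0,\dots,y_n)^{\mathrm T}=g(t)U(\overline{\bphi})\ba$ turns $\overline Q_{t,q}$ into
\[
y_0^2+y_1^2+\dots+y_n^2+\|y_1h_1+\dots+y_nh_n\|_{B_q}^2 .
\]
All eigenvalues of this form are at least $1$, and the largest is at least $\|h_1\|_{B_q}^2$. Hence $D_{\Z^{n+1}}(t,q)\ge R^t\|\varphi_1-\overline\varphi_1\|_{B_q}$. Let $s\mapsto s^*$ be the reflection of $B_q$ which reverses the $k$th coordinate. By \ref{A2} and the mean value theorem, $|\varphi_1(s)-\varphi_1(s^*)|\gg\|s-s^*\|$. Therefore $2\|\varphi_1-\overline\varphi_1\|_{B_q}\ge\|\varphi_1(s)-\varphi_1(s^*)\|_{B_q}\gg R^{-q}$.
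\end{proof}

\subsection{Dangerous sublattices}
Enlarge $C$ so that $C\ge\max\{2^n,\alpha^{-1},c^{-1}\}$, with $c$ from Lemma \ref{lm:functions}. Choose $\epsilon>0$, and then $K>0$, such that
\begin{equation}\label{eq:constants}
C^{2(n+1)^2\epsilon}\le b^{r_n},\qquad n\sum_{l\ge0}2^{-L(l)}\le\frac12,\qquad\text{where }L(l):=K+\epsilon l .
\end{equation}
Put $\lambda(l):=C^{L(l)+4}$. For $0\le i\le n+1$ define an upper and a lower threshold by
\[
\theta_i(l):=\kappa^i\lambda(l)^{2i^2},\qquad\theta_i'(l):=\theta_i(l)/\lambda(l),
\]
where $\kappa>0$ is so small that $\theta_i(0)\le C^{-1}$ for $1\le i\le n+1$. For these $i$ we have
\begin{equation}\label{eq:slow}
1\le\frac{\theta'_i(l+1)}{\theta'_i(l)}\le\frac{\theta_i(l+1)}{\theta_i(l)}\le b^{r_n},
\qquad\text{and so}\qquad\theta_i(l)\le C^{-1}b^{r_nl}\le C^{-1}R^l .
\end{equation}

\begin{definition}
A proper sublattice $\Delta$ of rank $i$ is \emph{$(q,l)$-dangerous} if $(q,l)$ is the first pair, in lexicographic order, for which
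\[
M_\Delta(q+l,q)<\theta_i(l).
\]
\end{definition}

This property depends only on $B_0,\dots,B_q$. By Lemma \ref{lm:estimates}(1) and \eqref{eq:slow}, it forces $q\ge1$. For such $\Delta$, let $f_\Delta\in\cF$ be a coordinate of $\bv^+_\Delta(q+l,\cdot)$ whose norm $\|\cdot\|_{B_{q-1}}$ is largest.

\subsection{Alice's rule}
Alice keeps a list of sublattices, which is initially empty. When Bob has played $B_p$, she does three things.
\begin{enumerate}[label=(\roman*)]
\item She adds the $(p,l)$-dangerous sublattices, for all $l\ge0$. Call the resulting list $\cL_p$. A $(q,l)$-dangerous member of $\cL_p$ is given the mass $2^{p-q-L(l)}$, and $\mu_p$ denotes the total mass.
\item She chooses $A_p$ by applying Lemma \ref{lm:functions}(2) to the functions $f_\Delta$, $\Delta\in\cL_p$, with these masses.
\item She deletes from the list every $\Delta$ with $\min_{A_p}|f_\Delta|\ge\alpha\|f_\Delta\|_{B_p}$.
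\end{enumerate}
Thus a sublattice is listed when it falls below the upper threshold. We shall prove that it never falls below the lower one.

\begin{proposition}\label{prop:main}
If Alice follows this rule, then for every $p\ge0$ we have $\mu_p\le1$ and
\begin{equation}\label{eq:invariant}
M_\Delta(t,p)\ge\theta'_i(t-p)\quad\text{for all $t\ge p$ and all $\Delta$ of rank $i\in\{1,\dots,n\}$.}
\end{equation}
\end{proposition}

\section{Counting dangerous sublattices}\label{sec:count}

\begin{proposition}\label{prop:count}
Suppose that \eqref{eq:invariant} holds for $p=q$. Then for each $l\ge0$ there is at most one $(q,l)$-dangerous sublattice of each rank.
\end{proposition}

We first draw three consequences from the minimality of the pair $(q,l)$.

\begin{lemma}\label{lm:first}
Let $\Delta$ be $(q,l)$-dangerous of rank $i$. Then
\begin{enumerate}
\item $M^+_\Delta(q+l,q-1)\ge\theta_i(l)$;
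\item $M^-_\Delta(q+l')\ge\theta_i(l')$ for all integers $0\le l'<l$;
\item $D_\Delta(q+l,q)\le C\theta_i(l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pair $(q-1,l+1)$ precedes $(q,l)$, so
\[
M_\Delta(q+l,q-1)\ge\theta_i(l+1)\ge\theta_i(l)>M^-_\Delta(q+l).
\]
The maximum defining $M_\Delta(q+l,q-1)$ is therefore attained by $M_\Delta^+$.

(2) The pair $(q,l')$ precedes $(q,l)$, so $M_\Delta(q+l',q)\ge\theta_i(l')$. On the other hand, by \eqref{eq:growth} and \eqref{eq:slow},
\[
M^+_\Delta(q+l',q)\le b^{-r_n(l-l')}M^+_\Delta(q+l,q)<b^{-r_n(l-l')}\theta_i(l)\le\theta_i(l').
\]
So this time the maximum is attained by $M_\Delta^-$.

(3) If $l=0$, apply Lemma \ref{lm:estimates}(3). If $l\ge1$, then (2), \eqref{eq:growth} and \eqref{eq:slow} give
\[
M^-_\Delta(q+l)\ge b^{-1}\theta_i(l-1)\ge b^{-2}\theta_i(l)>b^{-2}M^+_\Delta(q+l,q),
\]
and Lemma \ref{lm:estimates}(2) applies.
\end{proof}

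\begin{proof}[Proof of Proposition \ref{prop:count}]
Write $D_\Delta$ for $D_\Delta(q+l,q)$. Every sublattice $\Delta$, of any rank $k$, satisfies $D_\Delta\ge\theta'_k(l)$. For $k=0$ this says that $1\ge1/\lambda(l)$. For $1\le k\le n$ it follows from \eqref{eq:invariant} and Lemma \ref{lm:estimates}(2). For $k=n+1$ it follows from Lemma \ref{lm:estimates}(4) and \eqref{eq:slow}.

Suppose that $\Delta\ne\Delta'$ are both $(q,l)$-dangerous of rank $i$. Their spans differ, so $\Delta\cap\Delta'$ and $\Delta\vee\Delta'$ have ranks $i-j$ and $i+j$ for some $j\ge1$. By Lemmas \ref{lm:cov} and \ref{lm:first}(3),
\[
\lambda(l)^{4j^2-2}\theta_i(l)^2=\theta'_{i-j}(l)\,\theta'_{i+j}(l)\le D_{\Delta\cap\Delta'}D_{\Delta\vee\Delta'}\le D_\Delta D_{\Delta'}\le C^2\theta_i(l)^2 .
\]
This is impossible, because $\lambda(l)>C>1$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The strategy wins}\label{sub:wins}

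\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on $p$. Assume that $\mu_{p'}\le1$ for all $p'<p$.

We first prove \eqref{eq:invariant}. If $\Delta$ has not been listed at any stage up to and including $p$, then $M_\Delta(t,p)\ge\theta_i(t-p)$ by definition. So let $\Delta$ be $(q,l)$-dangerous with $q\le p$, and let $p'$ be the largest index with $p'\le p$ and $\Delta\in\cL_{p'}$. Either $p'=q$, or $\Delta$ belongs to $\cL_{p'-1}$ and has mass at most $1$ there. In both cases $p'-q\le L(l)+1$. It follows that
\[
\|f_\Delta\|_{B_p}\ge C^{-1}\|f_\Delta\|_{B_{p'}}\ge C^{-L(l)-3}\|f_\Delta\|_{B_{q-1}}\ge C^{-L(l)-4}\theta_i(l)=\theta'_i(l).
\]
The first inequality holds because either $p'=p$, or $\Delta$ was deleted at stage $p'$ and $B_p\subset A_{p'}$. The second is Lemma \ref{lm:functions}(1), applied $p'-q+1$ times. The third follows from Lemma \ref{lm:first}(1), since $\bv_\Delta^+$ has at most $2^n$ coordinates.

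Thus $M^+_\Delta(q+l,p)\ge\theta'_i(l)$. Now let $t\ge p$. If $t\ge q+l$, then \eqref{eq:growth} and \eqref{eq:slow} give
\[
M^+_\Delta(t,p)\ge b^{r_n(t-q-l)}\theta'_i(l)\ge\theta'_i(t-q)\ge\theta'_i(t-p).
\]
If $t<q+l$, then Lemma \ref{lm:first}(2) gives $M^-_\Delta(t)\ge\theta_i(t-q)\ge\theta'_i(t-p)$. This proves \eqref{eq:invariant}.

Proposition \ref{prop:count} now shows that at most $n$ sublattices are $(p,l)$-dangerous for each $l$. By \eqref{eq:constants}, the new members of $\cL_p$ have total mass at most $1/2$. The old members, if there are any, had total mass at most $\mu_{p-1}/4\le1/4$ at stage $p-1$, by the choice of $A_{p-1}$. Their masses have since doubled. Hence $\mu_p\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:winning}]
Let $s$ be the outcome of the game. For every $q\ge0$ and every $\Delta$ of rank $n$, Lemma \ref{lm:estimates}(2),(3) and \eqref{eq:invariant} give
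\[
C\|g(q)U(\bphi(s))\bv_\Delta\|\ge D_\Delta(q,q)\ge M_\Delta(q,q)\ge\theta'_n(0)>0 .
\]
By Lemma \ref{lm:dani}, $\bphi(s)\in\Bad(\br)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:family}]
The constant $\alpha$ does not depend on $\br$ or $\bphi$. By Theorems \ref{thm:winning} and \ref{thm:schmidt}, the set in Theorem \ref{thm:family} is the intersection of $\Omega$ with an $\alpha$-winning set, so it has dimension $m$.

For Theorem \ref{thm:main}, restrict a parametrization of $\mathcal U$ to an open set $\Omega$ on which it is bi-Lipschitz. For a non-degenerate curve this is possible because its derivative does not vanish identically. Theorem \ref{thm:family} then gives the lower bound, and the upper bound holds because $\dim_H\mathcal U\le m$.
\end{proof}

\subsection{The hyperplane game}\label{sub:haw}
We end with a strengthening which is not needed for the theorems above. In the hyperplane game with parameter $\beta\in(0,1)$, Alice answers a ball of radius $\rho$ by naming an affine hyperplane. Bob must then choose a sub-ball of radius $\beta\rho$ which misses the $\beta\rho$-neighbourhood of the hyperplane, and he loses if he cannot. A set is \emph{hyperplane absolute winning} if, for every $\beta$, Alice can ensure that Bob loses in this way or that the outcome lies in the set. By \cite[Proposition 8]{BNY21}, this agrees with the original definition in \cite{BFKRW}.

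\begin{theorem}
The set in Theorem \ref{thm:winning} is hyperplane absolute winning.
\end{theorem}

For analytic curves and manifolds this is due to \cite{BNY22} and \cite{DS}, and for $\R^n$ itself to \cite{BNY21}.

\begin{proof}
It suffices to find a substitute for Lemma \ref{lm:functions}(2). Fix $\beta$, and let $P$ be a non-zero polynomial. We claim that, starting from $\B$, Alice can force in $N(P)$ moves a ball on which $|P|\ge c(P)>0$, where $N(P)$ and $c(P)$ do not depend on Bob's play. This is clear for constants. Otherwise, by induction on the degree, she first forces $|\partial_jP|\ge c'>0$ for some $j$. She waits until the radius has a prescribed small value $\rho$, and names the zero set of the affine Taylor polynomial of $P$ at the centre of Bob's ball. On his next ball, $|P|\ge c'\beta\rho-O(\rho^2)\ge c'\beta\rho/2$.

Cover $\cP$ by finitely many, say $k$, of the sets $\{P':\max_{\B}|P'-P|<c(P)/3\}$ with $P\in\cP$. By \eqref{eq:taylor}, if $B$ is small, then each $f^B$ is within $c(P)/2$ of one of their centres $P$. Given countably many non-zero functions of finite total mass, one centre serves at least $1/k$ of the mass. So in a fixed number of moves Alice can force $|f|\gg\|f\|_B$ for that part of the family. She repeats this on the remaining functions, $u$ times in all, where $(1-1/k)^u\le1/4$. By Lemma \ref{lm:functions}(1), the norms on the intermediate balls are $\gg\|f\|_B$.

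Hence there are $N$ and $\alpha'>0$, depending only on $m$, $d$ and $\beta$, such that Alice can make Bob's $N$th ball $A$ satisfy $\min_A|f|\ge\alpha'\|f\|_B$ for all but a quarter of the mass. Regard $N$ moves as one round, and put $R=\beta^{-N}$ and $A_p=B_{p+1}$. Sections \ref{sec:strategy}, \ref{sec:count} and \ref{sub:wins} used only the radii of the balls $B_p$, the inclusions $B_{p+1}\subset A_p\subset B_p$ and the inequalities of Lemma \ref{lm:functions}. They therefore apply with $\alpha'$ in place of $\alpha$.
\end{proof}

\begin{thebibliography}{BFKRW12}

\bibitem[ABV18]{ABV}
J.~An, V.~Beresnevich and S.~Velani.
Badly approximable points on planar curves and winning.
\emph{Adv. Math.}, 324:148--202, 2018.

\bibitem[An16]{An}
J.~An.
2-dimensional badly approximable vectors and Schmidt's game.
\emph{Duke Math. J.}, 165:267--284, 2016.

\bibitem[Ber15]{Ber}
V.~Beresnevich.
Badly approximable points on manifolds.
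\emph{Invent. Math.}, 202:1199--1240, 2015.

\bibitem[BFKRW12]{BFKRW}
R.~Broderick, L.~Fishman, D.~Kleinbock, A.~Reich and B.~Weiss.
The set of badly approximable vectors is strongly $C^1$ incompressible.
\emph{Math. Proc. Cambridge Philos. Soc.}, 153:319--339, 2012.

\bibitem[BFS13]{BFS}
R.~Broderick, L.~Fishman and D.~Simmons.
Badly approximable systems of affine forms and incompressibility on fractals.
\emph{J. Number Theory}, 133:2186--2205, 2013.

\bibitem[BNY21]{BNY21}
V.~Beresnevich, E.~Nesharim and L.~Yang.
$\mathbf{Bad}(\mathbf w)$ is hyperplane absolute winning.
\emph{Geom. Funct. Anal.}, 31:1--33, 2021.

\bibitem[BNY22]{BNY22}
V.~Beresnevich, E.~Nesharim and L.~Yang.
Winning property of badly approximable points on curves.
\emph{Duke Math. J.}, 171:2841--2880, 2022.

\bibitem[BPV11]{BPV}
D.~Badziahin, A.~Pollington and S.~Velani.
On a problem in simultaneous Diophantine approximation: Schmidt's conjecture.
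\emph{Ann. of Math.}, 174:1837--1883, 2011.

\bibitem[BV14]{BV}
D.~Badziahin and S.~Velani.
Badly approximable points on planar curves and a problem of Davenport.
\emph{Math. Ann.}, 359:969--1023, 2014.

\bibitem[Dan85]{Dani}
S.~G. Dani.
Divergent trajectories of flows on homogeneous spaces and Diophantine approximation.
\emph{J. Reine Angew. Math.}, 359:55--89, 1985.

\bibitem[DS26]{DS}
S.~Datta and L.~Shao.
Hyperplane winning for bad in manifolds.
Preprint, arXiv:2610.12037, 2026.

\bibitem[EMM98]{EMM}
A.~Eskin, G.~Margulis and S.~Mozes.
Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture.
\emph{Ann. of Math.}, 147:93--141, 1998.

\bibitem[ES73]{ES}
P.~Erd\H os and J.~L. Selfridge.
On a combinatorial game.
\emph{J. Combin. Theory Ser. A}, 14:298--301, 1973.

\bibitem[FSU18]{FSU}
L.~Fishman, D.~Simmons and M.~Urba\'nski.
Diophantine approximation and the geometry of limit sets in Gromov hyperbolic metric spaces.
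\emph{Mem. Amer. Math. Soc.}, 254, 2018.

\bibitem[Kle98]{Kl}
D.~Kleinbock.
Flows on homogeneous spaces and Diophantine properties of matrices.
\emph{Duke Math. J.}, 95:107--124, 1998.

\bibitem[KM98]{KM}
D.~Kleinbock and G.~Margulis.
Flows on homogeneous spaces and Diophantine approximation on manifolds.
\emph{Ann. of Math.}, 148:339--360, 1998.

\bibitem[Sch66]{Sch66}
W.~M. Schmidt.
On badly approximable numbers and certain games.
\emph{Trans. Amer. Math. Soc.}, 123:178--199, 1966.

\bibitem[Sch69]{Sch69}
W.~M. Schmidt.
Badly approximable systems of linear forms.
\emph{J. Number Theory}, 1:139--154, 1969.

\bibitem[Wu26a]{Wu1}
C.~Wu.
$\mathbf{Bad}(\mathbf r;\mathbf s)$ is hyperplane absolute winning.
Preprint, arXiv:2609.22016, 2026.

\bibitem[Wu26b]{Wu2}
C.~Wu.
Bounded orbits on homogeneous spaces and bounded geodesics on locally symmetric spaces.
Preprint, arXiv:2610.24979, 2026.

\bibitem[Yan19]{Yang}
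L.~Yang.
Badly approximable points on manifolds and unipotent orbits in homogeneous spaces.
\emph{Geom. Funct. Anal.}, 29:1194--1234, 2019.

\end{thebibliography}
\end{document}
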